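# Atomic fibers of degenerations of curves and the Morsification conjecture

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

Let $f:X\to\Delta$ be a proper holomorphic map from a smooth surface to a disk. We call $f$ a degeneration of genus $g\ge 2$ if the fibers over $\Delta-\{0\}$ are smooth connected curves of genus $g$, and the fiber $F=f^{-1}(0)$ is singular and contains no $(-1)$-curve. The fiber $F$ *splits* if $f$ has a holomorphic deformation $f_t$ with at least two singular fibers for $t\neq0$. Otherwise it is *atomic*. A reduced curve with one node is atomic, and so is a multiple of a smooth curve ([T1]). Xiao and Reid asked for the list of atomic fibers ([R], [AK]). Their Morsification conjecture says that there are no others.

Horikawa [H] proved the conjecture for $g=2$, and Arakawa and Ashikaga [AA] studied hyperelliptic pencils. By Matsumoto and Montesinos [MM], the monodromy determines the topological type of a degeneration. By Terasoma [Te], degenerations of one topological type are connected by holomorphic deformations. This suggests a weaker problem: to split *some* degeneration of each topological type. Takamura [T3] solved it for $g\le5$, by constructing splitting families case by case (see the summary in [O]). An extension to $g=6$ by Okuda is reported in [E].

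These results are quoted in [E] as establishing the conjecture for $g\le 6$. However, they allow the complex structure to be changed, and we shall see that the two problems have different answers for every $g\ge4$. As far as I know, the conjecture for a given complex structure was open already for $g=3$, the case of main interest in [R].

In this paper we prove a splitting theorem which holds in every genus and for every complex structure. For a divisor $A$ supported on $F$, put $w(A)=\frac12(K_X\cdot A-A^2)$. Suppose that $F=\sum m_iC_i$ is reducible with simple normal crossings. We show that $F$ splits if $\sum_i w(C_i)>g$, and also if $F=\sum n_\alpha A_\alpha$ is a nontrivial decomposition into effective divisors with $\sum w(A_\alpha)<\sum w(C_i)$ (Theorem 3.2). In particular, an atomic fiber has at most $g$ components.

We then determine all atomic fibers of multiplicity at most two in every genus (Theorem 4.1), and all atomic fibers of genus at most five (Theorem 5.2). It follows that **the Morsification conjecture is true in genus three, and that it holds in genus $g$ exactly when $g\le3$**. In [E], Reid's conjecture on the Horikawa indices of genus three fibrations is deduced from the Morsification conjecture, and our theorem supplies that hypothesis. For $g\ge6$ we obtain restrictions on atomic fibers, but not a complete list.

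In §1 we reduce to fibers with normal crossings. In §2 we construct a finite dimensional space which controls the deformations of $f$. The splitting theorem is proved in §3, by a dimension count which constructs no explicit family. Fibers of multiplicity two are treated in §4. The classification is stated and proved in §5.

## §1 Deformations and patching

We write $v$ for the coordinate of $\Delta$, and $T$ for a disk with coordinate $t$. Both disks are shrunk when necessary. Write $F=\sum_{i=1}^r m_iC_i$ with $C_i$ irreducible, and put $|F|=\sum m_i$.

**Definition.** A *deformation* of $f$ is a proper flat holomorphic map $\mathcal X\to\Delta\times T$ whose restriction over $\Delta\times\{0\}$ is $f$. Its restriction over $\Delta\times\{t\}$ is denoted by $f_t:X_t\to\Delta$.

The surface $X_t$ is smooth, and the number $s$ of singular fibers of $f_t$ is independent of small $t\ne0$. The fibers of $f_t$ contain no $(-1)$-curve, since the limit of such a curve would be an effective divisor on which $K_X$ is negative.

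**Lemma 1.1.** *We have $s\geq1$. If $s=1$, the singular fiber $F'$ of $f_t$ is topologically equivalent to $F$. In particular, it has the same multiplicities and the same topological types of singular points.*

*Proof.* The monodromy along a circle near $\partial\Delta$ does not depend on $t$. By [MM], its conjugacy class determines the topological type of a relatively minimal family over a disk with at most one singular fiber. ∎

We shall construct deformations by patching. Cover $F$ by finitely many open sets $U_a\subset X$ without triple overlaps, such that each overlap is a thin neighborhood of a union of annuli in the smooth part of $F_{\rm red}$. Let $f_{a,t}$ be holomorphic families of functions on $U_a$ with $f_{a,0}=f$. Suppose that on each overlap there is a holomorphic family of embeddings $\Phi_t$ with $\Phi_0={\rm id}$ and $f_{b,t}\circ\Phi_t=f_{a,t}$. Gluing the sets $U_a\times T$ by these maps and shrinking, we obtain a deformation of $f$.

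Such a $\Phi_t$ exists if, locally along the annulus, $f_{a,t}=x_{a,t}^m$ and $f_{b,t}=x_{b,t}^m$, where $x_{a,0}=x_{b,0}$ is a reduced equation of the annulus. Indeed, extend a coordinate of the annulus to a function $y$, and define $\Phi_t$ by $x_{b,t}\circ\Phi_t=x_{a,t}$ and $y\circ\Phi_t=y$. This does not depend on the choice of the $m$-th root.

The next proposition is essentially contained in the criteria of [T1].

**Proposition 1.2.** *Let $F$ be atomic. If $F$ is reduced, it has exactly one singular point, which is a node. If $F$ is not reduced, then*

1. *$F_{\rm red}$ has only nodes, and the two branches at each node have different multiplicities;*
2. *the union of the multiple components of $F$ is connected.*

*Proof.* Let $F$ be reduced. Near each singular point replace $f$ by $f+t\ell$, where $\ell$ is a general affine function, and keep $f$ elsewhere. After patching, the number of singular fibers is the sum of the Milnor numbers. So this sum is one.

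Let $F$ be non-reduced. Near each singular point of $F_{\rm red}$ write $f=\prod_m u_m^m$, where $u_m$ is a reduced equation of the union of the branches of multiplicity $m$. Replace $f$ there by $\prod_m(u_m-c_mt)^m$, and patch. Choose the constants $c_m$ general. Then the line $t\mapsto (c_mt)_m$ avoids, for small $t\neq0$, the discriminants of the maps $(u_m,u_{m'})$ and the images of the maps $(u_m,u_{m'},u_{m''})$. Thus the curves $u_m=c_mt$ are smooth and pairwise transversal, and no three of them meet. The fiber $f_t^{-1}(0)$ is therefore non-reduced and satisfies (1). By Lemma 1.1, so does $F$.

If (2) fails, replace $f$ by $f+t$ near one connected component of the union of the multiple components, and patch along annuli in the reduced components. Then the fibers over $0$ and $t$ are both singular. ∎

Under condition (1) all the $C_i$ are smooth, so $F$ has simple normal crossings.

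## §2 A finite dimensional parameter space

Choose a relatively very ample line bundle $L$ on $X$ with $H^1(F,L)=0$. A basis of $f_*L$ embeds the fibers in a projective space, and gives an arc $\gamma:\Delta\to H$ in a Hilbert scheme. In any deformation of $f$ the bundle $L$ extends, because the fibers have no $H^2$, and its sections extend, because $H^1(F,L)=0$. So every deformation of $f$ is induced by a deformation $\Gamma(v,t)$ of $\gamma$.

The same holds for a *formal deformation*, that is, a compatible system of deformations over the rings $\mathbf C[t]/(t^k)$. It gives $\Gamma:{\rm Spec}\,\mathbf C[[v,t]]\to H$, and hence a flat projective family $\mathcal X\to{\rm Spec}\,\mathbf C[[v,t]]$. The scheme $\mathcal X$ is regular, since $X$ is smooth. Let $\mathbf K$ be an algebraic closure of $\mathbf C((t))$. Each $\varphi\in\mathbf K$ of positive valuation gives a fiber of $\mathcal X$ over $v=\varphi$.

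**Definition.** A formal deformation is *equisingular* if exactly one of these fibers is singular, and this fiber $F'$ satisfies $|F'|=|F|$.

**Proposition 2.1.**

1. *If $f$ has a formal deformation which is not equisingular, then $F$ splits.*
2. *There is a deformation of $f$ such that all singular fibers of $f_t$ are atomic for small $t\ne0$.*

*Proof.* We adapt Drinfeld's finite dimensional model of an arc space [D]. Replace $H$ by an affine neighborhood of $\gamma(0)$, embedded in $\mathbf C^N$. For $v\neq0$ the scheme $H$ is smooth at $\gamma(v)$, since $L$ has no $H^1$ on the smooth fiber. Thus $\gamma$ and all its deformations lie in one irreducible component $H_0$, say of codimension $l$.

Choose polynomials $p=(p_1,\dots,p_l)$ vanishing on $H_0$, with an $l\times l$ Jacobian minor $Q$ which is not identically zero on $\gamma$. Choose a polynomial $Q'$ which vanishes at all singular curves in $H_0$ and is not identically zero on $\gamma$. Put $J=QQ'$ and $d={\rm ord}_vJ(\gamma)$.

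Let $Y$ be the set of pairs $y=(q,\eta)$, where $q\in \mathbf C[v]$ is monic of degree $d$ and $\eta\in(\mathbf C[v]/(q^3))^N$, such that $\eta$ satisfies the equations of $H_0$ modulo $q^3$ and $J(\eta)\equiv0 \pmod q$. This is a scheme of finite type, with base point $y_0=(v^d,\gamma \bmod v^{3d})$. Each root $a$ of $q$ gives a curve $F_{y,a}$, corresponding to $\eta(a)\in H_0$.

A convergent or formal deformation $\Gamma$ gives an arc $y(t)$ through $y_0$. Namely, write $J(\Gamma)=q\cdot(\text{unit})$ by Weierstrass preparation, and put $\eta=\Gamma \bmod q^3$. The singular fibers of the deformation are exactly the singular curves among the $F_{y(t),a}$.

Conversely, let $y(t)$ be a holomorphic arc through $y_0$. Lift $\eta$ to an element of $\mathbf C\{v,t\}^N$ with $\eta(v,0)=\gamma(v)$. Then $J(\eta)=q\cdot(\text{unit})$ and $p(\eta)\equiv0 \pmod{tq^3}$. We use Tougeron's implicit function theorem ([Ar]): if $p(\eta)\equiv 0$ modulo $Q(\eta)^2\mathfrak a$ for a proper ideal $\mathfrak a$, then $p$ has a zero congruent to $\eta$ modulo $Q(\eta)\mathfrak a$. It gives $\Gamma\equiv\eta\pmod{tq^2}$ with $p(\Gamma)=0$.

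Near $\gamma(v)$, for small $v\ne0$, the set $p=0$ coincides with $H_0$. So $\Gamma$ lies in $H_0$ by the identity theorem. Thus $\Gamma$ defines a deformation of $f$, whose singular fibers are again the singular curves among the $F_{y(t),a}$.

Let $Y_s$ be the set of $y$ for which $F_{y,a}$ is singular for exactly $s$ distinct roots $a$. Let $Y_{\rm eq}\subset Y_1$ be the subset where the singular curve $F'$ has $|F'|=|F|$. These sets are constructible.

(1) The formal arc $y(t)$ has its generic point outside $Y_{\rm eq}$, so $y_0$ lies in the closure of $Y-Y_{\rm eq}$. Choose a holomorphic arc through $y_0$ which lies in $Y-Y_{\rm eq}$ for $t\neq0$. By Lemma 1.1, the corresponding deformation has at least two singular fibers.

(2) Let $s$ be maximal with $y_0\in\overline{Y_s}$. Choose a deformation whose arc $y(t)$ lies in $Y_s$ for $t\ne0$. For small $t_1\neq0$, the point $y(t_1)$ lies in no $\overline{Y_{s'}}$ with $s'>s$.

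Suppose that the fiber of $f_{t_1}$ over some $a$ splits. The splitting family is induced by a deformation of the germ of $\Gamma(\cdot,t_1)$ at $a$. By Weierstrass preparation, it deforms the factor of $q$ at $a$, together with $\eta$ modulo the cube of this factor. Keep the data at the other roots fixed. By the Chinese remainder theorem we get an arc through $y(t_1)$ which lies generically in some $Y_{s'}$ with $s'>s$. This is a contradiction. ∎

## §3 Obstructions and the splitting theorem

Until the end of Theorem 3.2, $F$ is reducible with simple normal crossings. Let $g_i$ be the genus of $C_i$, and put $b_i=-C_i^2>0$. For an effective divisor $A$ supported on $F$, put $N_A=\mathcal O_X(A)/\mathcal O_X$. Then
$$w(A)=\tfrac12(K_X\cdot A-A^2)=-\chi(N_A).$$
In particular $w(F)=g-1$ and $w(C_i)=g_i+b_i-1\ge1$. We put $W=\sum_iw(C_i)$.

**Definition.** A *decomposition* of $F$ is an expression $F=\sum_\alpha n_\alpha A_\alpha$, with integers $n_\alpha\ge1$ and nonzero effective divisors $A_\alpha=\sum_i a_{\alpha i}C_i$. The decomposition $F=1\cdot F$ is called *trivial*.

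Fix a decomposition. We regard $X$ as a germ along $F$, so coherent sheaves have no cohomology in degrees $\geq2$. Over a local Artin $\mathbf C$-algebra $\Lambda$, consider flat deformations $X_\Lambda$ of $X$, together with a function $f_\Lambda$ lifting $f$ and Cartier divisors $A_{\alpha,\Lambda}$ lifting $A_\alpha$, such that
$${\rm div}f_\Lambda=\sum n_\alpha A_{\alpha,\Lambda}.$$
We call these *deformations of the decomposition*. The lifting of cycles to deformations of a surface was studied by Laufer [L]; here the function $f$ must be lifted as well.

Locally we can choose equations $u_\alpha$ of the divisors with $\prod u_\alpha^{n_\alpha}=f_\Lambda$, and lift them arbitrarily along a small extension of $\Lambda$. So the problem is locally unobstructed. Put
$$\mathcal M=\Big\{((\nu_\alpha),\phi)\in\bigoplus_\alpha N_{A_\alpha}\oplus\mathcal O_X\ \Big|\ \phi/f\equiv\sum n_\alpha\nu_\alpha \bmod \mathcal O_X\Big\}.$$
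On a fixed lifting of the surface, the liftings of the divisors and of the function form a torsor under $\mathcal M$, tensored with the kernel of the extension. Infinitesimal automorphisms of the surface act through
$$\Theta_X\to\mathcal M,\qquad\theta\mapsto\big((\theta u_\alpha/u_\alpha),\ \theta f\big).$$
Let $\mathcal K$ be this complex, placed in degrees $0$ and $1$. By the usual Čech argument, the first order deformations are classified by $\mathbf H^1(\mathcal K)$, and there are complete functorial obstructions in $\mathbf H^2(\mathcal K)$.

Let $\mathcal K_0=[\Theta_X\to\mathcal M_0]$ be the complex for the decomposition $F=\sum m_iC_i$. Its differential is surjective. Indeed, at a node with $f=x^ay^b$, the sheaf $\mathcal M_0$ is generated by the images of $\partial_x$ and $\partial_y$, and at a point with $f=x^m$ it is generated by the image of $\partial_x$. Hence $\mathbf H^j(\mathcal K_0)=0$ for $j\ge2$.

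The formula $\nu_\alpha=\sum_ia_{\alpha i}\nu_i$ defines a map $\mathcal K_0\to\mathcal K$. There is an exact sequence
$$0\to\mathcal O_X\to\mathcal M\to\bigoplus N_{A_\alpha}\to0,$$
and a similar one for $\mathcal M_0$. So the cone of $\mathcal K_0\to\mathcal K$ is quasi-isomorphic to
$$\mathcal Q=\Big[\bigoplus_iN_{C_i}\to\bigoplus_\alpha N_{A_\alpha}\Big],$$
placed in degrees $0$ and $1$. Since $H^0(N_{C_i})=0$, we have $\mathbf H^0(\mathcal Q)=0$. The long exact sequence gives
$${\rm Coker}\big(\mathbf H^1(\mathcal K_0)\to\mathbf H^1(\mathcal K)\big)\simeq\mathbf H^1(\mathcal Q),\qquad\mathbf H^2(\mathcal K)\simeq\mathbf H^2(\mathcal Q).$$
These spaces are finite dimensional, and
$$\dim\mathbf H^1(\mathcal Q)-\dim\mathbf H^2(\mathcal Q)=-\chi(\mathcal Q)=W-\sum_\alpha w(A_\alpha).\tag{3.1}$$

The space $\mathbf H^1(\mathcal K)$ is infinite dimensional. We therefore apply the standard construction of a hull to a subspace.

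**Lemma 3.1.** *Let $V\subset\mathbf H^1(\mathcal K)$ be finite dimensional, and put $o=\dim\mathbf H^2(\mathcal K)$. Let $\mathfrak m$ be the maximal ideal of $S=\mathbf C[[V^*]]$. There are an ideal $I\subset\mathfrak m^2$ generated by $o$ elements and a formal deformation of the decomposition over $S/I$, whose first order part is given by the inclusion of $V$.*

*Proof.* Start with $I_1=\mathfrak m^2$, with $\phi_{1,j}=0$, and with the tautological deformation $\xi_1$ over $S/I_1$. Suppose that $\xi_k$ has been constructed over $S/I_k$, where $I_k=(\phi_{k,1},\dots,\phi_{k,o})+\mathfrak m^{k+1}$.

In a basis of $\mathbf H^2(\mathcal K)$, the obstruction to lifting $\xi_k$ to $S/\mathfrak mI_k$ is given by $o$ elements $\phi_{k+1,j}$ of $I_k$, taken modulo $\mathfrak mI_k$. Put $I_{k+1}=(\phi_{k+1,j})_j+\mathfrak mI_k$, and choose a lifting $\xi_{k+1}$ over $S/I_{k+1}$.

For $k\geq 2$, functoriality gives $\phi_{k+1,j}\equiv\phi_{k,j}$ modulo $\mathfrak mI_{k-1}=\mathfrak mI_k+\mathfrak m^{k+1}$. So we can choose representatives with $\phi_{k+1,j}\equiv\phi_{k,j}\pmod{\mathfrak m^{k+1}}$. For $k=1$ this congruence is automatic. It follows that $I_{k+1}=(\phi_{k+1,j})_j+\mathfrak m^{k+2}$ and $I_k=I_{k+1}+\mathfrak m^{k+1}$. Let $I$ be generated by the $o$ limits $\lim_k\phi_{k,j}$. ∎

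**Theorem 3.2.** *Let $F$ be reducible with simple normal crossings. Then $F$ splits in each of the following cases.*

1. *$W>g$.*
2. *$F$ has a nontrivial decomposition with $\sum_\alpha w(A_\alpha)<W$.*

*Proof.* In case (1) we use the trivial decomposition. Let $E\subset\mathbf H^1(\mathcal K)$ be the image of $\mathbf H^1(\mathcal K_0)$. In case (1), add to $E$ the class of the translation $f+\epsilon$, where $\epsilon^2=0$. Let $V$ be a complement of $E$. By (3.1), we have $\dim V>o$ in both cases.

The ring $S/I$ of Lemma 3.1 therefore has positive dimension. Choose a nonconstant local homomorphism $S/I\to\mathbf C[[t]]$. We obtain a formal deformation $\mathcal X\to{\rm Spec}\,\mathbf C[[v,t]]$ of $f$. The liftings of $A_\alpha$ are proper over each $\mathbf C[t]/(t^k)$. By Grothendieck's existence theorem, they define Cartier divisors $\mathcal A_\alpha$ on $\mathcal X$, with $\sum n_\alpha\mathcal A_\alpha={\rm div}\,v$. By Proposition 2.1 (1), it suffices to show that $\mathcal X$ is not equisingular.

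Suppose that it is. After replacing $t$ by a root of $t$, the singular fiber lies over $v=\varphi\in t\mathbf C[[t]]$, and its components are defined over $\mathbf C((t))$. Their closures $\mathcal C_\beta$ are Cartier divisors on the regular scheme $\mathcal X$, flat over $\mathbf C[[t]]$. Write
$${\rm div}(v-\varphi)=\sum_\beta\mu_\beta\mathcal C_\beta,\qquad\text{where}\quad\sum\mu_\beta=|F|.$$
Restricting to $t=0$ and comparing the sums of the multiplicities, we see that each $\mathcal C_\beta$ restricts to a single $C_i$ with coefficient one. Two different $\mathcal C_\beta$ cannot restrict to the same $C_i$, since their generic fibers would be distinct curves with intersection number $C_i^2<0$. So we can number them so that $\mathcal C_i$ lifts $C_i$, and
$${\rm div}(v-\varphi)=\sum m_i\mathcal C_i.\tag{3.2}$$
In case (2), the fiber over $v=0$ is reducible or non-reduced, hence singular. Thus $\varphi=0$. Each $\mathcal A_\alpha$ is then a combination of the $\mathcal C_i$, and restriction to $t=0$ gives
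$$\mathcal A_\alpha=\sum_ia_{\alpha i}\mathcal C_i.\tag{3.3}$$

Let $(t^k)$ be the ideal generated by the image of $\mathfrak m$ in $\mathbf C[[t]]$. Modulo $t^{k+1}$, our deformation is the pullback by $\epsilon\mapsto t^k$ of a first order deformation, whose class $\xi$ is a nonzero element of $V$. In particular, it is trivial modulo $t^k$. Since $H^0(N_{C_i})=0$, the liftings $\mathcal C_i$ are also trivial modulo $t^k$. Then (3.2) gives $\varphi\equiv ct^k\pmod{t^{k+1}}$ for some $c\in\mathbf C$.

Hence the $\mathcal C_i$ modulo $t^{k+1}$ come from liftings of the $C_i$ to the first order deformation $\xi$. These liftings satisfy (3.2) with $\varphi=c\epsilon$, and in case (2) they satisfy (3.3) with $c=0$. This means that $\xi\in E$, which contradicts $V\cap E=0$. ∎

**Corollary 3.3.** *Let $f$ be any degeneration of genus $g$, and put $D=F-F_{\rm red}$.*

1. *If $F$ is atomic, it has at most $g$ components.*
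2. *If $h^1(\mathcal O_D)\le1$, then $f$ has a deformation all of whose singular fibers are reduced curves with one node.*

*Proof.* Statement (1) follows from Proposition 1.2, Theorem 3.2 (1) and the inequality $w(C_i)\ge1$.

For (2), we first show that a non-reduced atomic fiber has $h^1(\mathcal O_D)\ge2$. If $F=mC$, then $C$ is smooth of genus at least two, and the claim is clear. Otherwise let $\nu$ be the number of nodes of $F_{\rm red}$. If $\nu=1$, the two components have the same multiplicity, so $\nu\ge2$ by Proposition 1.2. Computing $w(F_{\rm red})$ in two ways gives $W-\nu=g-1+\chi(\mathcal O_D)$. Since $W\le g$, we get $h^1(\mathcal O_D)\ge\nu\ge2$.

Now take the deformation of Proposition 2.1 (2). Let $\mathcal D$ be the divisorial part of the zero scheme of the relative differential $df_t$. For small $t\ne0$, its fiber $\mathcal D_t$ is the sum of the divisors $F'-F'_{\rm red}$ over the singular fibers $F'$ of $f_t$. Moreover $\mathcal D_0\le D$. By semicontinuity,
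$$h^1(\mathcal O_{\mathcal D_t})\le h^1(\mathcal O_{\mathcal D_0})\le h^1(\mathcal O_D)\le1.$$
So all the atomic fibers $F'$ are reduced, and Proposition 1.2 applies. ∎

## §4 Fibers of multiplicity two

By Proposition 1.2, a non-reduced atomic fiber with all $m_i\le2$ has the form
$$F=2C+R.\tag{4.1}$$
Here $C$ is a smooth connected curve, and $R$ is a smooth curve, possibly disconnected or empty, which meets $C$ transversally. Let $P=C\cap R$, regarded as a divisor on $C$.

**Theorem 4.1.** *A fiber of the form (4.1) is atomic if and only if $h^0(C,\mathcal O_C(P))=1$.*

*Proof.* Suppose first that $\tau$ is a nonconstant section of $\mathcal O_C(P)$. We construct a deformation by patching.

Remove from $C$ small closed disks around the points of $P$. The rest is a Stein submanifold, so it has a Stein neighborhood by [S]. Extend $\tau$ to a function $\tilde\tau$ there, and use the family $f+t^2\tilde\tau$. Near $R$, away from $P$, use $f$.

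Near $p\in P$, choose coordinates with $f=x^2y$. If $\tau$ is regular at $p$, use $f+t^2\tau(y)$. If $\tau$ has a pole at $p$, we may assume that $\tau=-1/y$ on $C$, and we use
$$x^2y+2tx=y(x+t/y)^2-t^2/y.$$

Along the annuli in $R$ all these functions are submersions, so they patch. Choose the annuli in $C$ so that $d\tau\neq0$ on them. At a pole, first change the coordinate $x$ to $x+t/y$. The two families on an overlap then have the form $f+t^2\tau_0$ and $f+t^2\tau_1$, where $\tau_0$ and $\tau_1$ both restrict to $\tau$ on $C$.

Locally write $f=\zeta^2$ and $\tau_1=\tau_0+2\zeta a$. Then $(\zeta,\tau_0)$ is a coordinate system, and
$$f+t^2\tau_1=(\zeta+t^2a)^2+t^2(\tau_0-t^2a^2).$$
So the required map $\Phi_t$ is $(\zeta,\tau_0)\mapsto(\zeta+t^2a,\ \tau_0-t^2a^2)$. It does not depend on the sign of $\zeta$, and is therefore defined along the whole annulus.

For $t\ne0$, the function $\zeta^2+t^2\tau_0$ has no critical point. A multiple component of a fiber of $f_t$ would converge to $C$, and so would meet these overlaps. Thus all fibers of $f_t$ are reduced, and $F$ splits by Lemma 1.1.

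Conversely, suppose that $h^0(\mathcal O_C(P))=1$, and take any deformation of $f$. By the Morse lemma with parameters, near each point of $C-P$ there are coordinates on $\mathcal X$ with
$$f_t=x^2+\varphi(y,t),\qquad\varphi(y,0)=0.$$
Subtracting a function of $t$ from $f_t$, we may assume that $\varphi(0,t)=0$ in one chart, centered at a point $p_0$.

We shall use the following remark. Suppose that $x^2+t^k\varphi_1\equiv x'^2+t^k\varphi_1'\pmod{t^{k+1}}$, where $k\geq1$ and $x=x'$ is an equation of $C$ at $t=0$. Then $t^k$ divides $(x-x')(x+x')$, so it divides $x-x'$. Hence $\varphi_1=\varphi_1'$ on $C$.

Assume that all the functions $\varphi$ are divisible by $t^k$. By the remark, their coefficients of $t^k$ define a holomorphic function $\tau$ on $C-P$.

Let $p\in P$. The quotient of $\mathbf C\{x,y\}$ by the Jacobian ideal $(xy,x^2)$ of $x^2y$ is $\mathbf Cx\oplus\mathbf C\{y\}$. So, by successive changes of coordinates near $p$,
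$$f_t\equiv x^2y+2\beta(t)x+\psi(y,t)\pmod{t^{k+1}},$$
where $\beta$ and $\psi$ vanish at $t=0$. For $y\ne0$, the right hand side is $y(x+\beta/y)^2+\psi-\beta^2/y$. Applying the remark to each order up to $k$, we obtain
$$\psi-\beta^2/y\equiv t^k\tau\pmod{t^{k+1}}.\tag{4.2}$$
Thus $\tau$ has at most a simple pole at $p$. It is therefore constant, and it vanishes at $p_0$. So $\tau=0$, and all the $\varphi$ are divisible by $t^{k+1}$.

By induction, all the $\varphi$ vanish. Then (4.2) gives $\psi\equiv\beta^2\equiv0\pmod{t^{k+1}}$ for every $k$. So at $p$, modulo any power of $t$, the function $f_t$ can be written as $x^2y$, and lies in its relative Jacobian ideal. By Krull's theorem, $f_t$ itself lies in that ideal.

All critical points of $f_t$ are close to $C$, and we have shown that they lie on $f_t^{-1}(0)$. Hence $F$ is atomic. ∎

Let $h$ be the genus of $C$, and put $b=-C^2$, so that $\deg P=2b$. Let $R_j$ be the components of $R$, of genus $h_j$, and put $\nu_j=C\cdot R_j$. Then $R_j^2=-2\nu_j$, and adjunction gives
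$$g=2h-1+b+\sum_j(h_j+\nu_j-1).\tag{4.3}$$
For $R\neq\emptyset$ we get $W-g=2b-h$. A general effective divisor of degree $2b$ has $h^0=1$ exactly when $2b\le h$. So the inequality in Theorem 3.2 (1) is sharp.

Every choice of $(C,P,R)$ with $P$ of positive even degree occurs. Take a line bundle $N$ on $C$ with $N^{2}\simeq\mathcal O_C(-P)$. Its total space carries a function with divisor twice the zero section plus the fibers over $P$. The total space of $\mathcal O_{R_j}(-2\,C\cap R_j)$ carries a function with divisor the zero section plus twice the fibers over $C\cap R_j$. Near the points of $P$ all these functions have the form $x^2y$, so plumbing gives a degeneration with fiber (4.1).

## §5 Small configurations and the main theorem

**Lemma 5.1.** *Let $F$ be reducible and satisfy condition (1) of Proposition 1.2. Let $M$ be the largest multiplicity. Then $W\ge3$. If $W\le5$, one of the following holds.*

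1. *Every multiplicity is $M$ or $M/2$.*
2. *$W=5$, and $F=eF'$ with $e=\gcd(m_i)$ and $K_X\cdot F'\le4$.*

*Proof.* Let $C$ be a component of multiplicity $M$, of genus $h$, and put $b=-C^2$. For the other components put $x_i=m_i/M$ and $\nu_i=C\cdot C_i$, and let $n=\sum\nu_i$. Intersecting $F$ with each component gives
$$\sum\nu_ix_i=b,\qquad b_ix_i=\nu_i+\sum_{C_j\ne C,C_i}(C_i\cdot C_j)x_j.\tag{5.1}$$
If $\nu_i>0$, then $x_i<1$, so $b_i>\nu_i$ and $w(C_i)\ge\nu_i$. Also $n>b$. Hence
$$W\ge w(C)+n\ge h+2b\ge3.$$

Now let $W\le5$. Call a connected component $B$ of $F_{\rm red}-C$ a *branch*. Its intersection matrix is negative definite. Put $W_B=\sum_{C_i\subset B}w(C_i)$ and $\sigma_B=\sum_{C_i\subset B}\nu_ix_i$. Then $\sum_BW_B\le4$, and $\sum_B\sigma_B=b$ is an integer.

*Case 1: $W_B\le3$ for all branches.* First we show that each branch is a chain with all $b_i\ge2$.

Suppose that $b_i=1$. By (5.1), $\nu_i=0$, and $C_i$ has at least two nodes, since a single node would join equal multiplicities. If two of them lie on one curve $C_j$, then $b_j\ge5$. If they lie on different curves $C_j$ and $C_k$, then $1/b_j+1/b_k<1$. In both cases $W_B\ge4$, which is excluded.

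So all $b_i\geq 2$, and $\sum_{C_i\subset B}(b_i-1)\le3$. Three $(-2)$-curves cannot form a cycle in a negative definite configuration. If two curves of $B$ meet more than once, they make up $B$, they meet twice, and $(b_i,b_j)=(2,3)$. Then (5.1) gives $x_i\geq x_j=\nu_i+\nu_j\ge1$, which is impossible. Thus $B$ is a chain.

Solving (5.1), with $x_i<1$ whenever $\nu_i>0$, we obtain the following list, up to reversal of the chain.

| $(b_i)$ | $\sum(b_i-1)$ | $(\nu_i)$ | $\sigma_B$ |
|---|---|---|---|
| $(2)$ | 1 | $1$ | $1/2$ |
| $(3)$ | 2 | $1;\ 2$ | $1/3;\ 4/3$ |
| $(2,2)$ | 2 | $(1,0)$ | $2/3$ |
| $(4)$ | 3 | $1;\ 2;\ 3$ | $1/4;\ 1;\ 9/4$ |
| $(2,3)$ | 3 | $(1,0);\ (0,1);\ (1,1);\ (0,2)$ | $3/5;\ 2/5;\ 7/5;\ 8/5$ |
| $(2,2,2)$ | 3 | $(1,0,0)$ | $3/4$ |

A branch from the last three rows can be accompanied only by one branch of type $(2)$. So $2\sigma_B$ is an integer, and $B$ is of type $(4)$ with $\nu=2$ and $x=1/2$.

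A branch from the second or third row must be accompanied by another such branch. Then there are no further branches, both consist of rational curves, $w(C)=1$ and $W=5$. The two values of $\sigma_B$ are either $1/3,\,2/3$, with $(h,b)=(1,1)$, or $4/3,\,2/3$, with $(h,b)=(0,2)$. The primitive cycle $F'$ has multiplicity $3$ along $C$, and $K_X\cdot F'$ is $4$ or $2$ respectively. This is case (2).

In all remaining cases each branch is a single curve with $x=1/2$, and (1) holds.

*Case 2: $W_B=4$ for some branch.* Then $B$ is the only branch, $W=5$, and $(h,b)$ is $(0,2)$ or $(1,1)$. The curve $F_{\rm red}$ has at least $r-2+n$ nodes. Summing over all components, including $C$, we have
$$\sum b_i=\sum_{\rm nodes}\Big(\frac{m_i}{m_j}+\frac{m_j}{m_i}\Big)>2(r-2+n).$$
Hence $5=W\ge h+r+2n-3$.

If $(h,b)=(0,2)$, this forces $r=2$ and $n=3$. Then (5.1) gives $b_1=9/2$, which is impossible.

If $(h,b)=(1,1)$, then $n=2$ and $r\le3$. For $r=2$ we get $x_1=1/2$, and (1) holds. For $r=3$ equality holds above. So $B$ consists of two rational curves meeting once, with $b_1+b_2=6$.

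If $(\nu_1,\nu_2)=(1,1)$, then $x_1+x_2=1$ and $x_i=2/(b_i+1)$, so $b_1=b_2=3$. If $(\nu_1,\nu_2)=(2,0)$, then $x_1=1/2=b_2x_2$ and $b_1=4+1/b_2$, so $b_2=1$. In both cases $x_1=x_2$, contrary to the hypothesis. ∎

We can now classify the atomic fibers of small genus.

**Theorem 5.2.** *Let $f$ be a degeneration of genus $g$, with $2\le g\le5$. Its singular fiber $F$ is atomic if and only if it is one of the following.*

1. *A reduced curve with exactly one node and no other singular point.*
2. *A multiple of a smooth curve.*
3. *A divisor $2C+R$, where $C$ is smooth of genus two, and $R$ is smooth and meets $C$ transversally in exactly two points, which are not conjugate under the hyperelliptic involution of $C$.*

*In case (3), either $g=4$ and $R$ consists of two disjoint rational curves, or $g=5$ and $R$ is one rational curve or the disjoint union of a rational and an elliptic curve.*

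*Every degeneration of genus at most five has a deformation whose singular fibers all belong to this list. In particular, every degeneration of genus three has a deformation whose singular fibers are curves with one node or double smooth curves of genus two.*

*Proof.* The listed fibers are atomic, by the Morse lemma, by [T1] and by Theorem 4.1 respectively.

Conversely, let $F$ be atomic and not of type (1) or (2). By Proposition 1.2, it is non-reduced and reducible, and it satisfies the hypothesis of Lemma 5.1. Theorem 3.2 (1) gives $W\le g\le5$.

Suppose that $F=eF'$ with $e\ge2$. Then $w(F')=(g-1)/e\le2<W$, so $F$ splits by Theorem 3.2 (2). Hence $\gcd(m_i)=1$. In case (2) of Lemma 5.1 we would then have $g\le3<W$, a contradiction. So the multiplicities are $1$ and $2$, and $F$ has the form (4.1) with $b\ge1$.

By Theorem 4.1, $h^0(\mathcal O_C(P))=1$, and Riemann–Roch gives $h\ge2b$. Now (4.3) and $g\le5$ force $h=2$, $b=1$ and $\sum_j(h_j+\nu_j-1)=g-4$. This gives the stated possibilities for $g$ and $R$. On a curve of genus two, two distinct points form a divisor with $h^0=1$ exactly when they are not conjugate.

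The last assertions follow from Proposition 2.1 (2). ∎

**Corollary 5.3.** *For $g\ge2$, the Morsification conjecture holds in genus $g$ if and only if $g\le3$.*

*Proof.* For $g\le3$, case (3) of Theorem 5.2 does not occur. For $g\ge4$, take $C$ of genus two with two non-conjugate points. Attach a rational curve at one of them and a curve of genus $g-4$ at the other. By §4, this gives an atomic fiber $2C+R$ of genus $g$. ∎

In case (3) of Theorem 5.2, moving the two points into conjugate position preserves the topological type and makes the fiber split. This explains why these fibers do not appear in the classification of [T3].
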